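\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\vac}{|0\rangle}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\br}[3]{\{#1\,{}_{#2}\,#3\}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Self-Dual Gauge Theory as a Vertex Algebra in Four Dimensions}
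\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vertex algebras in higher dimensions were introduced as a tool for constructing non-free quantum field models. For every simple gauge group we construct a four-dimensional vertex algebra that quantizes all gauge invariant local observables of self-dual $\mathcal N=4$ super Yang--Mills theory. It is superconformal, and it has finite-dimensional energy eigenspaces, a unique vacuum, an energy--momentum tensor and a nondegenerate two-point function. Its correlation functions are rational and exact in the coupling constant. We prove that it is not a subquotient of any algebra of Wick polynomials in generalized free fields. Hilbert space positivity is not asserted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

In two-dimensional conformal field theory many interacting models can be constructed exactly, as algebras of local fields under the operator product expansion (OPE). In higher dimensions an equally algebraic description is available for theories with \emph{global conformal invariance}, whose correlation functions are rational \cite{NT}. The corresponding notion of \emph{vertex algebra} is due to Nikolov \cite{N}. Bakalov and Nikolov \cite{BN} developed its formal calculus and found its Jacobi identity. The purpose of this theory is to turn the construction of non-free four-dimensional models into a problem of algebra. In particular, Nikolov, Stanev and Todorov \cite{NST} proposed to look for a non-abelian gauge theory whose gauge invariant fields have rational correlation functions.

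The conformal examples found in this program are built from free or generalized free fields \cite{N,BNRT}. Under positivity, scalar fields of dimension two are known to give nothing else \cite{NRT}. The examples in the recent and more general framework of \cite{Mo} are generalized free fields as well.

Twistor theory suggests a different candidate. The self-dual Yang--Mills equations are solved by holomorphic bundles on twistor space \cite{Wa}, and so is their $\mathcal N=4$ extension \cite{Si,Wi,PS,BMS}. Costello \cite{C} showed that local holomorphic theories on twistor space lead to correlation functions that are singular only on light cones. He quantized several such theories perturbatively, and he noted that the one-loop anomaly cancels for $\mathcal N=4$. Twistor Feynman rules for the correlation functions of the chiral stress tensor multiplet were given in \cite{CDE}, and form factors are computed from a two-dimensional chiral algebra in \cite{CP,CMP}. As far as we know, the algebra of all gauge invariant local fields of such a theory, with its conformal symmetry, has not been constructed.

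The main result of the present paper (Theorem~\ref{main}) is such a construction. For every complex simple Lie algebra we obtain a vertex algebra $V$ in four dimensions, depending polynomially on a coupling constant $g$ and on $\hbar$. At $\hbar=0$ it is the algebra of classical observables of self-dual $\mathcal N=4$ super Yang--Mills theory, with its nonlinear field equations. At $g=0$ it is the algebra of invariant Wick polynomials in the free multiplet. The superconformal algebra $\mathfrak{psl}(4|4)$ acts on $V$, and the energy eigenspaces have the same finite dimensions as in the free theory. For $g\hbar\ne0$ the algebra is not a subquotient of any algebra of Wick polynomials, even if one allows infinitely many generalized free fields with an indefinite metric (Theorem~\ref{nonfree}). The self-dual action is not real in Lorentzian signature, and we do not obtain a positive scalar product. Thus we construct an interacting gauge theory in the category of conformal vertex algebras, but not a model of the Wightman axioms.

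The proof evaluates no loop integrals. It uses a grading, familiar from \cite{Wi,BMS}, in which the fields have charges $0,\dots,4$ and $\hbar$ has charge $4$. Identities of charge less than $4$ cannot receive quantum corrections. We show that, where the gauge group acts freely, two supercharges reduce all generators and relations to charge at most $2$. On such a chart the quantum algebra is built from classical solutions with sources, and classical symmetries lift to it. The charts are then glued. Quantizing on charts and gluing is an idea taken from the chiral de Rham complex \cite{MSV}; see \cite{FLN} for its analogy with self-dual gauge theory. The two supercharges are those of \cite{VW}, and our use of nilpotent sources is modeled on \cite{RS}.

The paper is organized as follows. Sect.~\ref{classical} describes the classical observables and their presentations. In Sect.~\ref{trees} we construct tree-level correlation functions, and in Sect.~\ref{charts} we quantize on a chart. The main results are stated and proved in Sect.~\ref{results}. Sect.~\ref{conclusions} contains concluding remarks.

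\section{The Classical Theory}\label{classical}

In this section we fix notation, recall the self-dual gauge theory, and prove the algebraic facts about its observables that will be needed for quantization.

\subsection{Notation}\label{notation}
The letters $x,y,z$ denote four-component variables, $z^2$ is the Euclidean square, and $x_{ij}=x_i-x_j$. All spaces are complex superspaces. The words ``commutative'' and ``symmetric'' are meant in the super sense, and Koszul signs are suppressed. As in \cite{BN}, $M\ps{z}_{z^2}$ is the localization at $z^2$ of the space of power series with coefficients in $M$. The \textbf{singular part} of such a series is its class modulo $M\ps z$. Equality of singular parts is denoted by $\equiv$.

A \textbf{vertex algebra} is a vertex algebra over $\CC^4$ in the sense of \cite[Definition~4.1]{BN}. It has a vacuum $\vac$, translations $T_\mu$, and mutually local fields $a(z)$ with $a(z)b\in V\ps z_{z^2}$. We use the following results of \cite[Corollary~4.4, Lemma~5.2, Proposition~4.5]{BN}. A translation invariant, local and complete system of fields generates a vertex algebra. The fields of $a$ and $b$ commute if and only if $a(z)b\equiv0$. If all generating fields commute, the vertex algebra is a commutative algebra with derivations $T_\mu$, and $a(z)b=(e^{z\cdot T}a)b$.

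We also use Nakayama's lemma for graded $\CC[\hbar]$-modules that are bounded below, with $\hbar$ of positive degree. A homogeneous map is surjective if it is so modulo $\hbar$. It is bijective if it is so modulo $\hbar$ and $\hbar$ acts injectively on the target.

\subsection{Fields and Symmetries}
Let $\g$ be a complex simple Lie algebra, with adjoint group $G$ and Killing form $(\cdot,\cdot)$. The fields $\Phi$ are a connection $\nabla=d+gA$, with field strength $F$, and the following $\g$-valued fields: odd spinors $\chi_{i\dot\alpha}$ and $\psi^i_\alpha$, scalars $\phi_{ij}=-\phi_{ji}$, and a self-dual two-form $B_{\alpha\beta}$. Here $1\le i,j\le4$, and $\alpha$, $\dot\alpha$ are spinor indices for the two $\mathfrak{sl}_2$ factors of $\mathfrak{so}_4$. The action is \cite{Si}, \cite[(3.16)]{BMS}
\begin{equation}\label{action}
\begin{split}
S=\int\Bigl(&(B^{\alpha\beta},F_{\alpha\beta})
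+(\psi^i_\alpha,\nabla^{\alpha\dot\alpha}\chi_{i\dot\alpha})
+\epsilon^{ijkl}(\nabla^\mu\phi_{ij},\nabla_\mu\phi_{kl})\\
&+g\,\epsilon^{ijkl}(\phi_{ij},[\chi_k^{\dot\alpha},\chi_{l\dot\alpha}])\Bigr)d^4x ,
\end{split}
\end{equation}
where numerical coefficients have been absorbed in the fields. We assign a \textbf{charge} and a \textbf{dimension} as follows:
\[
\begin{array}{l|ccccccc}
&A&\chi&\phi&\psi&B&g&\hbar\\ \hline
\text{charge}&0&1&2&3&4&0&4\\
\text{dimension}&1&3/2&1&3/2&2&0&0
\end{array}
\]
Derivatives have charge $0$ and dimension $1$. The action has charge $4$. For a graded space $M$, we write $M_k$ and $M_{\le k}$ for its parts of charge $k$ and at most $k$.

We need two known facts about the classical theory \cite{Si,Wi,PS,BMS}. In both, the fields may have coefficients in a finite-dimensional local commutative superalgebra.

\smallskip
(F1) \emph{Superconformal symmetry.} Let $\s=\mathfrak{psl}(4|4)=\s_{-1}\oplus\s_0\oplus\s_1$, where $\s_0=\mathfrak{so}_6\oplus\mathfrak{sl}_4$ and $\s_{\pm1}$ are odd. Each element of $\s_k$ gives a local, gauge covariant variation of the fields, of charge $k$ and polynomial in $g$, which preserves $S$. This remains true on $S^4=\RR^4\cup\{\infty\}$, with conformally coupled scalars. The relations of $\s$ hold on gauge invariant functions of solutions. The space $\s_1$ is spanned by eight elements of dimension $-1/2$ and by the supercharges $Q_{\alpha i}$ of dimension $1/2$, which commute with the translations $T_\mu$. On solutions, $[Q_{\alpha i},Q_{\beta j}]$ is a nonzero multiple of $\epsilon_{\alpha\beta}$ times the gauge transformation with parameter $g\phi_{ij}$.

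\smallskip
(F2) \emph{Penrose--Ward correspondence.} Let $\varpi\colon\CC P^3\to S^4$ be the twistor fibration, and let $L_x\subset\CC P^3$ be the line corresponding to $x\in\CC^4$. The lines $L_x$ and $L_y$ meet exactly when $(x-y)^2=0$. A smooth solution on an open set $\Omega\subset\RR^4$ determines a holomorphic $G$-bundle on the part of $\CC P^{3|4}$ over $\varpi^{-1}\Omega$. If $L_x\subset\varpi^{-1}\Omega$ and the bundle is trivial on $L_x$, then it determines a holomorphic solution near $x$, uniquely up to gauge transformations. For real $x$ this is the original solution.

\smallskip
For $\xi\in\s$ we set $\xi_z=e^{-z\cdot\ad T}\xi$. This is a polynomial in $z$.

\subsection{Local Observables}
Let $\cJ$ be the $\CC[g]$-algebra generated by the components at $x=0$ of $F,\chi,\phi,\psi,B$ and their covariant derivatives, viewed as functions of a formal solution. The algebra of \textbf{classical observables} is
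\[
\cC=\cJ^G .
\]
By (F1), $\s$ acts on $\cC$ by derivations.

Let $U$ be the span of the totally symmetrized spinor components of the covariant derivatives of $F_{\dot\alpha\dot\beta},\chi,\phi,\psi,B$, with the $\g$-index omitted. We use the standard identification
\begin{equation}\label{U}
U=\bigl\{\deg\lambda-\deg\tilde\lambda=\deg\eta-2\bigr\}
\subset\CC[\lambda_1,\lambda_2,\tilde\lambda_1,\tilde\lambda_2]\otimes{\textstyle\bigwedge}[\eta_1,\dots,\eta_4].
\end{equation}
The charge is $\deg\eta$, and $\phi_{ij}$ corresponds to $\eta_i\eta_j$. At $g=0$ the supercharge $Q_{\alpha i}$ acts as multiplication by $\lambda_\alpha\eta_i$. This is what we mean by its action on $U$.

The \textbf{level} is the dimension minus half the charge. It is preserved by $Q_{\alpha i}$, and on $U$ it equals $\deg\tilde\lambda$. Each level of $U$ is finite-dimensional, and $U_0$ lies in levels $\ge2$.

\begin{lemma}\label{jets}
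We have $\cJ=\CC[g]\otimes\Sym(\g^*\otimes U)$.
\end{lemma}

\begin{proof}
In the radial gauge $x\cdot A=0$, elements of $\cJ$ are the same as polynomials in the Taylor coefficients of the fields. We solve the field equations in order of increasing dimension. At each step one has to invert, on homogeneous polynomials, the operator $d^+$, a Dirac operator, the Laplacian, or $d^*$ on self-dual forms. The first three are surjective. The image of the last consists of the coclosed one-forms, and the right-hand side is coclosed by the Noether identity of gauge invariance and the equations already solved. Hence formal solutions are freely parameterized by those of the equations at $g=0$. The symmetrized covariant derivatives differ from these parameters by polynomials in parameters of lower dimension.
\end{proof}

We single out the two supercharges
\[
Q_1=\lambda_1\eta_1+\lambda_2\eta_2,\qquad Q_2=\lambda_1\eta_3+\lambda_2\eta_4 .
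\]
For $r=1,2$, let $\Lambda_r$ be the exterior algebra on $Q_1,\dots,Q_r$. It acts on $\cC$. From \eqref{U} we read off
\begin{equation}\label{onto}
U_3=Q_1U_2+Q_2U_2,\qquad U_4=Q_1Q_2U_2 .
\end{equation}
Every nonzero linear combination $Q$ of $Q_1,Q_2$ has the form $\lambda_1\eta_1'+\lambda_2\eta'_2$ in a suitable basis $\eta'_i$. It is a Koszul differential, whose cohomology on the ambient algebra of \eqref{U} is $\eta_1'\eta_2'\,\CC[\tilde\lambda]\otimes\bigwedge[\eta_3',\eta_4']$. Therefore
\begin{equation}\label{koszul}
H(U,Q)=\CC\phi_Q,\qquad \phi_Q=\eta_1'\eta_2' .
\end{equation}
This class has charge $2$ and level $0$. By (F1), $Q^2$ acts on $\cJ$ as a nonzero multiple of the gauge transformation with parameter $g\phi_Q$.

\subsection{Presentations in Low Charge}

\begin{definition}\label{presented}
Let $\cA$ be a commutative algebra graded by non-negative charge, on which $Q_1,\dots,Q_r$ act as anticommuting odd derivations of charge $1$. Put $m=4-r$. We call $\cA$ \textbf{$r$-presented} if it is generated by $\Lambda_r\cA_{\le m}$ and has the following property. Let $Z$ be a commutative algebra with $r$ anticommuting odd derivations. Let $\cA_{\le m}\to Z$ be a unital even linear map that respects products and the $Q_a$ whenever the result has charge at most $m$. Then this map extends to a $\Lambda_r$-equivariant homomorphism $\cA\to Z$.
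\end{definition}

Choose three disjoint sets, each with $\dim\g$ elements, from a basis of $U_0$. Each set gives $\g$-valued variables $e_1,\dots,e_{\dim\g}$, whose determinant is invariant. Denote the three determinants by $h_1,h_2,h_3\in\cC_0$. They involve disjoint sets of variables, so they form a regular sequence in $\cJ$.

\begin{lemma}\label{onepres}
Let $h$ be the product of a nonempty subset of $\{h_1,h_2,h_3\}$. Then $\cC[1/h]$ and its specialization at $g=0$ are $1$-presented. Moreover, $\cC[1/h]$ is generated by $\Lambda_2\,\cC[1/h]_{\le2}$.
\end{lemma}

\begin{proof}
Where $h\ne0$, one of the three sets $\{e_a\}$ is a basis of $\g$. Hence $\cC[1/h]$ is freely generated over its part of charge $0$ by the elements $(e_a,\Psi)$, with $\Psi$ in a homogeneous basis of $U_{>0}$. We have $Q(e_a,\Psi)=(e_a,Q\Psi)$ up to products of elements of positive charge and terms linear in generators $(e_b,\Psi_1)$ with $\Psi_1$ of lower level. The last assertion now follows from \eqref{onto}.

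By \eqref{koszul}, $U_3$ has a basis $\{Q_1\Psi'\}\cup\{\Psi''\}$ such that $\{Q_1\Psi''\}$ is a basis of $U_4$. After a triangular change, the free generators of charges $3$ and $4$ are therefore $Q_1(e_a,\Psi')$, $(e_a,\Psi'')$ and $Q_1(e_a,\Psi'')$. Given a map as in Definition~\ref{presented}, send $Q_1(e_a,\Psi'')$ to $Q_1$ of the image of $(e_a,\Psi'')$. The resulting homomorphism commutes with $Q_1$ in charge $0$ and on all generators, hence everywhere.
\end{proof}

From here until Sect.~\ref{results} we set $g=1$. A formal solution $p$ is called \textbf{regular} if its fields of positive charge vanish and the values at $p$ of the elements of $U_0$ generate the Lie algebra $\g$. Then there are Lie monomials $e_a$ in these elements that form a basis of $\g$ at $p$. Where their determinant is nonzero, $G$ acts freely. By Luna's theorem \cite{L}, the quotient map is there a principal bundle over a smooth base.

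\begin{lemma}\label{twopres}
Let $p$ be regular. There are $h_0\in\cC_0$ with $h_0(p)\ne0$, and elements $u_j\in\cC$ of definite charge, with the following properties.

{\rm(a)} The differentials $du_j$ form a basis of the K\"ahler differentials of $\cC[1/h_0]$.

{\rm(b)} The span of the $u_j$ is a free $\Lambda_2$-module generated in charges $\le2$.

{\rm(c)} For every nonzero $h\in\cC_0$, the algebra $\cC[1/h_0h]$ is $2$-presented.
\end{lemma}

\begin{proof}
We use the following criterion \cite{BGG,AAH}: a finite-dimensional graded $\Lambda_2$-module is free if and only if every nonzero linear combination $Q$ of $Q_1,Q_2$ has zero cohomology on it. If a free module has no charges above $4$, its generators have charge at most $2$.

Choose $d$ such that the $e_a$ involve only levels $\le d$. Let $U'\subset U$ be the sum of these levels, and let $\cC'=\Sym(\g^*\otimes U')^G$. This subalgebra is stable under $\Lambda_2$. After inverting $\det(e_a)$, the algebra $\cC$ is freely generated over $\cC'$ by the $(e_a,\Psi)$ with $\Psi$ of level $>d$. By \eqref{koszul}, each of these levels of $U$ is free over $\Lambda_2$. We may thus replace these generators by the elements $q(e_a,\Psi)$, where $q\in\{1,Q_1,Q_2,Q_1Q_2\}$ and $\Psi$ runs over free generators. This change is triangular if we order first by level and then by charge.

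It remains to find coordinates for $\cC'$. Its cotangent space at $p$ is the kernel $M$ of the surjection
\[
\iota\colon\g^*\otimes U'\to\g^*
\]
transpose to the infinitesimal action of $G$ at $p$. The derivation $Q$ induces an operator $Q_p$ on $\g^*\otimes U'$, which differs from $1\otimes Q$ by terms lowering the level. Let $\kappa\colon\g^*\to\g^*\otimes\phi_Q$ be the obvious isomorphism. Then $Q_p^2=c\,\kappa\iota$ with $c\ne0$, while $Q_p\kappa$, $\iota Q_p$ and $\iota\kappa$ vanish. Hence $Q_p+\iota-c\kappa$ is a differential on $(\g^*\otimes U')\oplus\g^*$.

Filter this complex by level, placing the last summand in level $0$. The associated graded differential is $1\otimes Q-c\kappa$, which is acyclic by \eqref{koszul}. So the complex is acyclic. It contains $(M,Q_p)$ as a subcomplex, and the quotient is an isomorphism $\g^*\to\g^*$. Thus $M$ is acyclic for every $Q$, and so it is free. Lift its free generators to $\cC'$ and apply $\Lambda_2$. The differentials of the elements obtained form a basis near $p$. This proves (a) and (b).

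For (c), note that the localized algebra is freely generated over its part of charge $0$ by the $u_j$ of positive charge. For a free generator $u$ in (b), send $qu$ to $q$ of the image of $u$, and conclude as in Lemma~\ref{onepres}.
\end{proof}

\section{Tree Functions}\label{trees}

In this section we construct tree-level correlation functions around an instanton and show that their only singularities are poles on light cones. We then remove the dependence on the instanton.

\subsection{Solutions with Nilpotent Sources}\label{sources}
By \cite[Theorem~8.4]{AHS}, there is a connection $A^0$ on $S^4$ with $F_{\alpha\beta}=0$ whose holonomy group is the compact form of $G$. Let $\Phi^0$ be the solution with this connection and all other fields zero. Since $A^0$ is real analytic, the covariant derivatives of its curvature at any point span $\g$. So the jet of $\Phi^0$ is regular at every point. We denote the jet at $0$ by $p$, and we fix $h_0$ and $u_j$ as in Lemma~\ref{twopres}.

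Write $\delta_\gamma\Phi^0$ for the gauge variation with parameter $\gamma$. One can read off $\gamma$ from the variation of the derivatives of the curvature. Hence near every point there is a linear differential operator $P$ with $P\delta_\gamma\Phi^0=\gamma$.

\begin{lemma}\label{pure}
Let $v$ solve the linearized field equations at $\Phi^0$ on an open set where $P$ is defined. If $df(v)$ vanishes there for all $f\in\cC$, then $v=\delta_{Pv}\Phi^0$.
\end{lemma}

\begin{proof}
Near a regular jet, the quotient by $G$ is a principal bundle. So at each point $v$ has the jet of a gauge variation, and the parameter has the jet of $Pv$.
\end{proof}

A \textbf{probe} is a finite sum of functionals $\int\rho\,f(\Phi)\,d^4x$, where $f$ is a gauge invariant differential polynomial and $\rho\in C_c^\infty(\RR^4\setminus0)$. Impose the gauge condition $d_{A^0}^*(A-A^0)=0$ with a Lagrange multiplier. The Hessian of $S$ at $\Phi^0$ then becomes a direct sum of elliptic operators, and its kernel $\mathcal K$ is finite-dimensional. By Lemma~\ref{pure} and continuity, an element of $\mathcal K$ annihilated by the differentials of all probes is a gauge variation, so it is zero. Choose probes $c_\nu$ that vanish at $\Phi^0$ and whose differentials form a basis of $\mathcal K^*$.

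Let $R$ be a finite-dimensional local commutative algebra, or a formal power series ring, with maximal ideal $\mathfrak m$. Let $S'$ and $c'_\nu$ be polynomials in probes with coefficients in $\mathfrak m$. Let $\Omega$ be a ball about $0$ that avoids the supports of all probes involved. For distinct points $x_1,\dots,x_n\in\Omega$ and gauge invariant differential polynomials $f_i$, consider the functional
\begin{equation}\label{func}
S+S'+\sum_\nu\mu_\nu(c_\nu+c'_\nu)+\sum_{i=1}^n\varepsilon_if_i(\Phi)(x_i).
\end{equation}
Here the $\mu_\nu$ are Lagrange multipliers, $\varepsilon_i$ has the parity of $f_i$, and $\varepsilon_i^2=0$.

We look for critical points of the form $\Phi=\sum_I\varepsilon_I\Phi_I$, with $I\subset\{1,\dots,n\}$, that reduce to $\Phi^0$ modulo $\mathfrak m$ and the $\varepsilon_i$. Each $\Phi_I$ is an $R$-valued distribution, smooth outside $\{x_i:i\in I\}$. Such expressions can be differentiated and multiplied, because $\varepsilon_I\varepsilon_J=0$ unless $I$ and $J$ are disjoint. So \eqref{func} is well defined on them.

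With all multipliers included, the Hessian at $\Phi^0$ is invertible on distributions, and its inverse does not enlarge singular supports. Induction on powers of the maximal ideal gives a unique critical point. The multiplier $b$ of the gauge condition satisfies $d_A^*d_{A^0}b=0$, by the gauge invariance of \eqref{func}. Since $d^*_{A^0}d_{A^0}$ is invertible, $b=0$. Thus \eqref{func} has a critical point, unique up to gauge transformations. It solves the field equations on $\Omega\setminus\{x_1,\dots,x_n\}$.

Define $W(f_1(x_1),\dots,f_n(x_n))\in R$ to be the coefficient of $\varepsilon_1\cdots\varepsilon_n$ in the critical value. It is symmetric in the insertions. By stationarity,
\begin{equation}\label{envelope}
W(f_1(x_1),\dots,f_n(x_n))=\text{coefficient of $\varepsilon_2\cdots\varepsilon_n$ in }f_1(\Phi)(x_1),
\end{equation}
where $\Phi$ is the critical point for $\varepsilon_1=0$. So $W$ depends only on the class of $f_1$ in $\cC$, and by symmetry the same holds for every $f_i$.

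\subsection{Light-Cone Singularities}
Below, $X$ denotes a possibly empty list of insertions.

\begin{proposition}\label{cone}
There is a bilinear \textbf{bracket}
\[
\br fy{f'}\in\cC\ps y_{y^2}\big/\cC\ps y,\qquad f,f'\in\cC,
\]
of charge $-4$, with the following property. For every choice of the data in \eqref{func}, the functions $W$ have germs at the origin in $R\ps{x_1,\dots,x_n}[1/x_{ij}^2]$, and they satisfy:

\smallskip
{\rm(T1)} $W$ is multilinear and symmetric, $W(1(x))=1$, and replacing $f_i$ by $T_\mu f_i$ amounts to applying $\partial/\partial x_i^\mu$;

\smallskip
{\rm(T2)} $W\bigl((ff')(x),X\bigr)=\sum_{X=X'\sqcup X''}W(f(x),X')\,W(f'(x),X'')$;

\smallskip
{\rm(T3)} $W(f(x+y),f'(x),X)\equiv W\bigl(\br fy{f'}(x),X\bigr)$, after expansion in $y$.
\end{proposition}

\begin{proof}
At distinct real points, (T1) and (T2) follow from \eqref{envelope}. The rest of the proof has three steps.

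\emph{Step 1: continuation in one variable.} Choose a ball $\mathbb B\subset\CC^4$ about $0$ such that, for $x\in\mathbb B$, the line $L_x$ lies over $\Omega$ and the twistor bundle of $\Phi^0$ is trivial on it. A nilpotent deformation of a trivial bundle on a line is trivial. Fix distinct real $x_2,\dots,x_n\in\mathbb B$. By (F2) and \eqref{envelope}, $W$ extends to a single-valued holomorphic function of $x_1$ on the complement in $\mathbb B$ of the cones $x_{1j}^2=0$.

\emph{Step 2: the singularity at $x_2$.} Write the solution in \eqref{envelope} as $\Phi'+\varepsilon_2v$, where $\Phi'$ does not involve $\varepsilon_2$. Near $x_2$, the field $\Phi'$ is a smooth solution. We put it in the radial gauge centered at $x_2$, where it is analytic by (F2). The distribution $v$ solves the linearized equations with source $-df_2$, supported at $x_2$. By a local infinitesimal gauge transformation we arrange that $\partial\cdot v_A=0$.

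The components $v_A,v_\chi,v_\psi,v_B$ obey first order equations. Apply to each the adjoint of its leading part, and adjoin the first derivatives of $v_\phi$ as new unknowns. We obtain a system
\begin{equation}\label{laplace}
(\partial^2+M^\mu\partial_\mu+M')\,\tilde v=\sigma ,
\end{equation}
where $\sigma$ is a combination of derivatives of the delta function at $x_2$, of order bounded in terms of $f_2$. The matrices $M^\mu,M'$ and the coefficients of $\sigma$ are differential polynomials in $\Phi'$.

By Hadamard's construction \cite{H,Gu}, a system \eqref{laplace} with analytic coefficients has, modulo analytic functions, a local fundamental solution
\[
\frac{K_0(x,x')}{(x-x')^2}+K_1(x,x')\log(x-x')^2 .
\]
Here $K_0,K_1$ are analytic, and their Taylor coefficients on the diagonal are universal polynomials in those of $M^\mu,M'$. Together with analytic elliptic regularity this gives, for $y=x_{12}$,
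\begin{equation}\label{hadamard}
df_1(v)(x_1)=\frac{E(y)}{(y^2)^N}+E'(y)\log y^2+\text{analytic}.
\end{equation}
The functions $E,E'$ are analytic, and $N$ depends only on $f_1,f_2$. The Taylor coefficients of $E$ are universal polynomials in those of $\Phi'$. The construction commutes with constant gauge transformations, so these polynomials belong to $\cC$. We define $\br{f_1}y{f_2}$ as the singular part of $E(y)/(y^2)^N$, having chosen representatives of the elements of $\cC$ linearly and homogeneously. The bracket has charge $-4$ because $S$ has charge $4$.

By Step 1, the logarithm does not contribute to $W$. Hence $(x_{12}^2)^NW$ is holomorphic near the vertex of the cone $x_{12}^2=0$, and (T3) holds at real points. By Hartogs' theorem, a function that extends holomorphically across one point of an irreducible hypersurface extends across all of it. The cones are irreducible in $\mathbb B$ and meet in codimension two. It follows that
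\[
\widetilde W=\prod_{i<j}(x_{ij}^2)^{N(f_i,f_j)}\,W
\]
extends holomorphically to $\mathbb B$ in each variable, when the others are real and distinct.

\emph{Step 3: joint continuation.} Let $\Gamma_1,\dots,\Gamma_n$ be the intersections with $\mathbb B$ of disjoint open convex cones in $\RR^4$ with vertex $0$. They are locally pluriregular. Let $\omega_j$ be the regularized relative extremal function of $\Gamma_j$ in $\mathbb B$. The cross theorem \cite{JP} states that a function on $\prod\Gamma_j$ which extends holomorphically to $\mathbb B$ in each variable separately extends holomorphically to $\{\sum_j\omega_j(x_j)<1\}$. In suitable linear coordinates $\Gamma_j$ contains a product of intervals with endpoint $0$, so $\omega_j(0)=0$. Thus $\widetilde W$ extends to a neighborhood of the origin of $\CC^{4n}$. Moving the variables one at a time, we see that the extension agrees with $\widetilde W$ at all nearby configurations of distinct real points. So (T1)--(T3) hold for the germs.
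\end{proof}

\begin{remark}\label{coupling}
The bracket is a form of the Peierls bracket of the action. If $g$ is kept in \eqref{laplace}, the same construction gives a bracket polynomial in $g$. At $g=0$ it is the singular part of a single contraction with the free propagators. Since $S_g(\Phi)=g^{-2}S_1(g\Phi)$, rescaling the fields identifies $\cC[1/g]$ with $\cC|_{g=1}[g^{\pm1}]$ and multiplies the bracket by $g^2$.
\end{remark}

\subsection{Universal Tree Functions}
For each $n$, choose a permutation invariant linear functional on the elements of degree $0$ in $\CC[x_1,\dots,x_n][1/x_{ij}^2]$ that sends $1$ to $1$. Applying it to the part of degree $0$ of $W$ gives a \textbf{constant term} $w(f_1,\dots,f_n)\in R$. For a nonzero monomial $J=u_{j_1}\cdots u_{j_n}$ put $w_J=w(u_{j_1},\dots,u_{j_n})$.

\begin{lemma}\label{indep}
For any finite set of monomials $J$ of positive degree, one can choose $S'$ over a power series ring $\CC\ps t$ so that the differentials of the $w_J$ at $t=0$ are linearly independent.
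\end{lemma}

\begin{proof}
Only finitely many $u_j$ occur. For a probe $c$, let $v_c$ be the first order change of the critical point $\Phi^0$ caused by adding $c$ to the functional. We claim that there are probes $c^j$, vanishing at $\Phi^0$, with $du_i(v_{c^j})(0)=\delta_i^j$.

Otherwise some nonzero linear combination $f$ of the $u_j$ satisfies $df(v_c)(0)=0$ for all $c$. By the symmetry of the Hessian, the response $v$ to the source $f(0)$ is then annihilated by all $dc$. By Lemma~\ref{pure}, near $0$ the distribution $v-\delta_{Pv}\Phi^0$ is supported at $0$. The Hessian of $S$ maps it to $-df$. Since the Hessian is formally self-adjoint, $df$ vanishes on all formal solutions of the linearized equations. This contradicts Lemma~\ref{twopres}(a).

Now let $c^J=c^{j_1}\cdots c^{j_n}$ and $S'=\sum_Jt_Jc^J$. The derivative of the critical value with respect to $t_J$ at $t=0$ is $c^J(\Phi)$, where
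\[
c^j(\Phi)=\sum_i\varepsilon_i\,df_i(v_{c^j})(x_i)+O(\varepsilon^2).
\]
So $\partial w_I/\partial t_J=0$ if $\deg I<\deg J$. If the degrees are equal, it is a nonzero multiple of $\delta_{IJ}$. The Jacobian matrix is triangular and invertible.
\end{proof}

\begin{corollary}\label{poisson}
For $f,f',f''\in\cC$ and $\xi\in\s$, we have
\begin{align}
\br fy{f'f''}&=\br fy{f'}f''+f'\br fy{f''},\label{leib1}\\
\br{ff'}y{f''}&=(e^{y\cdot T}f)\br{f'}y{f''}+(e^{y\cdot T}f')\br fy{f''},\label{leib2}\\
\xi\br fy{f'}&=\br{\xi_yf}y{f'}+\br fy{\xi f'}.\label{covbr}
\end{align}
\end{corollary}

\begin{proof}
An element of $\cC$ is determined by its Taylor series at $p$ in finitely many $u_j$. By Lemma~\ref{indep}, it is therefore zero if its one-point function vanishes for all choices of data. Now \eqref{leib1} and \eqref{leib2} follow from (T1)--(T3).

Adjoin to $R$ a parameter $\theta$ of square zero, and vary the fields by $\theta\xi$. This preserves $S$ and changes each probe by $\theta$ times a probe. So it transforms \eqref{func} into a functional of the same kind with the same critical value, in which $f_i$ is replaced by $f_i+\theta\xi_{x_i}f_i$. Comparing (T3) for the two functionals, with $X$ empty, gives \eqref{covbr}.
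\end{proof}

From now on let
\[
\cA=\cC[1/h_0h_1h_2h_3].
\]
The bracket extends to localizations by \eqref{leib1} and \eqref{leib2}. A \textbf{tree system} on a localization of $\cC$, with values in an arbitrary commutative algebra $R$, is a family of series $W\in R\ps{x_1,\dots,x_n}[1/x_{ij}^2]$ satisfying (T1)--(T3). By (T3), the order of the pole along $x_{ij}^2=0$ is at most that of $\br{f_i}y{f_j}$, whatever the other insertions are.

By (T2), $W$ is in its $i$-th argument a differential operator along the homomorphism $f\mapsto W(f(x_i))$. Such operators extend uniquely to a localization if the inverted elements are sent to units, and identities between them persist. So a tree system extends uniquely to the localization at $h$ whenever $w(h)$ is invertible.

\begin{proposition}\label{universal}
Given a homomorphism $\cA\to R$, and an element of $R$ of the appropriate parity for each monomial $J$ of degree $\ge2$, there is a unique tree system on $\cA$ for which these are the map $f\mapsto w(f)$ and the elements $w_J$.
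\end{proposition}

\begin{proof}
By the preceding remark, it suffices to prove this with $\cC[1/h_0]$ in place of $\cA$. Conditions (T1)--(T3) are polynomial equations for the Taylor coefficients of the numerators $\widetilde W$. Let $\cB$ be the commutative algebra defined by these generators and relations. We must show that the natural map from the polynomial algebra $\cC[1/h_0][w_J:\deg J\ge2]$ to $\cB$ is bijective. It is injective by Lemma~\ref{indep}, applied to the Taylor series at $p$ of an element of the kernel.

Let $\cB'$ be the image. It contains the coefficients of the one-point functions. Suppose that it contains those of all functions with fewer than $n$ insertions, and consider the $n$-point functions with coefficients in the $\cB'$-module $\cB/\cB'$. By (T3) they have no pole along any $x_{ij}^2=0$, so they are power series. By (T1), their Taylor coefficients are multiples of constant terms $w(f_1,\dots,f_n)$. By (T2), the constant term is a derivation in each argument. It vanishes when all arguments are among the $u_j$, so it vanishes identically by Lemma~\ref{twopres}(a). By induction, $\cB'=\cB$.
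\end{proof}

\begin{corollary}\label{state}
There is a $\Lambda_2$-equivariant tree system on $\cA$ with values in $\cA$ such that $W(f(x))=e^{x\cdot T}f$ and the $n$-point function lowers the charge by $4(n-1)$.
\end{corollary}

\begin{proof}
Take the identity homomorphism and $w_J=0$. Let $\tau=1+\theta Q_a$, with $\theta$ an odd parameter. By \eqref{covbr}, both $\tau W(f_1,\dots,f_n)$ and $W(\tau f_1,\dots,\tau f_n)$ are tree systems. They have the same data, because the span of the $u_j$ is stable under $Q_a$. So they coincide. The statement about charge follows in the same way: for $t\ne0$, let $\tau$ multiply charge $k$ by $t^k$, and compare $\tau W$ with $t^{-4(n-1)}W(\tau f_1,\dots,\tau f_n)$.
\end{proof}

\section{Quantization on a Chart}\label{charts}

In this section we show that a presentation in low charge determines a quantization. We then quantize $\cA$ and lift its symmetries.

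\subsection{Spanning and Lifting}
Let $\cA'$ be a commutative algebra graded by charge, with derivations $T_\mu$, a bracket, and an action of $\Lambda_r$ compatible with both.

\begin{definition}
A \textbf{quantization} of $\cA'$ is a $\CC[\hbar]$-linear vertex algebra $V$ with the following properties. It is graded by charge, the grading is bounded below, and $\hbar$ acts injectively. The $Q_a$, $a\le r$, act on it as anticommuting derivations of charge $1$ that commute with $T_\mu$. Finally, there is an equivariant isomorphism of graded vertex algebras $V/\hbar V=\cA'$, $a\mapsto\bar a$, under which $\hbar^{-1}$ times the singular part of $a(z)b$ reduces to $\br{\bar a}z{\bar b}$.
\end{definition}

Put $m=4-r$. If $\cA'$ has no charges below $1-r$, then $\hbar V$ has no charges $\le m$. Hence
\begin{equation}\label{low}
V_{\le m}=\cA'_{\le m}.
\end{equation}

Now suppose that $\cA'$ is $r$-presented. Let $f\mapsto\hat f$ be a homogeneous linear map from $\cA'_{\le m}$ to a graded $\CC[\hbar]$-linear vertex algebra with an action of $\Lambda_r$ by derivations. Consider the following relations:

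\smallskip
(R1) $\hat1=\vac$ and $\widehat{T_\mu f}=T_\mu\hat f$; also $\widehat{Q_af}=Q_a\hat f$ if $f$ has charge $<m$;

\smallskip
(R2) $(q\hat f)(z)\hat f'\equiv\hbar\,\widehat{\br{qf}z{f'}}$ for $q\in\Lambda_r$;

\smallskip
(R3) $\hat f(z)\hat f'|_{z=0}=\widehat{ff'}$ if the charges of $f$ and $f'$ add up to at most $m$.

\smallskip\noindent
The bracket in (R2) has charge at most $m$, so the relation makes sense. In (R3) the bracket has negative charge, so the product is regular by (R2). By \eqref{low}, all three relations hold in any quantization of $\cA'$.

\begin{lemma}\label{span}
Assume {\rm(R1)--(R3)}, and let $V''$ be the subalgebra generated over $\CC[\hbar]$ by the $q\hat f$. Then $V''/\hbar V''$ is commutative, and $f\mapsto\hat f$ extends to a surjective homomorphism $\cA'\to V''/\hbar V''$.
\end{lemma}

\begin{proof}
By the Leibniz rule, $(q\hat f)(z)\,q'\hat f'$ is a linear combination of terms $q_1\bigl((q_2\hat f)(z)\hat f'\bigr)$. By (R2), its singular part has coefficients in $\hbar V''$. So $V''/\hbar V''$ is a commutative algebra. It is generated by the $q\hat f$, whose span is stable under $T_\mu$. The homomorphism exists by (R1), (R3) and Definition~\ref{presented}. It is equivariant, so its image contains the generators.
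\end{proof}

\begin{lemma}\label{lift}
Let $V'$ and $V^\sharp$ be quantizations of $\cA'$ and $\cA^\sharp$. Assume that $\cA'$ is $r$-presented and that $\cA^\sharp$ has no charges below $1-r$. Then every homomorphism $\varphi\colon\cA'\to\cA^\sharp$ that respects the charge, $T_\mu$, $\Lambda_r$ and the bracket lifts to a unique graded equivariant homomorphism $V'\to V^\sharp$.
\end{lemma}

\begin{proof}
Using \eqref{low}, put $\hat f=(f,\varphi f)\in V'\times V^\sharp$. After dividing (R2) by $\hbar$, relations (R1)--(R3) are identities of charge at most $m$. They hold modulo $\hbar$, so they hold exactly. By Lemma~\ref{span}, the projection $V''\to V'$ is bijective modulo $\hbar$, and hence bijective. Thus $V''$ is the graph of a lift. The lift is unique because $\Lambda_rV'_{\le m}$ generates $V'$.
\end{proof}

\subsection{Existence}

\begin{theorem}\label{exist}
The algebra $\cA$, with its action of $\Lambda_2$, has a quantization $V^{\cA}$.
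\end{theorem}

\begin{proof}
Let $W$ be the tree system of Corollary~\ref{state}, and let $\cG=\Lambda_2\cA_{\le2}$. This space is stable under $T_\mu$ and $Q_a$, and it has no charges above $4$. For a list $X$ of insertions from $\cG$, define
\begin{equation}\label{corr}
\langle X\rangle=\sum_{\mathcal P}\ \prod_{X'\in\mathcal P}\hbar^{|X'|-1}W(X'),
\end{equation}
where $\mathcal P$ runs over the partitions of $X$ into nonempty blocks.

We first build a vertex algebra with these correlation functions. Consider the families $a=(a(X))_X$, multilinear and symmetric in the insertions $f_i(x_i)$ from $\cG$, with
\[
a(X)\in\cA[\hbar]\ps{x_0,x_1,\dots,x_n}[1/x_{ij}^2].
\]
We require that the pole along $x_{ij}^2=0$, for $i,j\ge1$, has order at most that of $\br{f_i}y{f_j}$, and that the order along $x_{0i}^2=0$ is bounded in terms of $a$ and $f_i$. On the space of such families define
\[
\vac(X)=\langle X\rangle,\qquad T_\mu=\frac{\partial}{\partial x_0^\mu},\qquad
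(f(z)a)(X)=a(f(x_0+z),X),
\]
where the last expression is expanded in $z$. The pole bounds show that $f(z)$ is a field, and it is translation invariant. The series $f(z)f'(z')a$ and $f'(z')f(z)a$ are two expansions of $a(f(x_0+z),f'(x_0+z'),X)$. They agree after multiplication by a power of $(z-z')^2$ that depends only on $f,f'$. So the fields are local, and they generate from $\vac$ a vertex algebra $V^{\cA}$.

By Corollary~\ref{state}, this algebra is graded by charge. The $Q_a$ act on families through their action on values and arguments. They annihilate $\vac$ and satisfy $[Q_a,f(z)]=(Q_af)(z)$, so they are derivations. Since the coefficients lie in $\cA[\hbar]$, the element $\hbar$ acts injectively and $\bigcap_n\hbar^nV^{\cA}=0$.

Put $\hat f=f(z)\vac|_{z=0}$. Relation (R1) is clear. In \eqref{corr}, a pole between two insertions arises only from the partitions in which they share a block, so (R2) follows from (T3). For (R3), let the charges of $f$ and $f'$ add up to at most $2$. A block of $n$ insertions containing both has a value of charge at most
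\[
2+4(n-2)-4(n-1)<0,
\]
so it vanishes. At coinciding points, the remaining partitions add up to $\langle(ff')(x),X\rangle$ by (T2).

By Lemmas~\ref{twopres} and~\ref{span}, there is a surjection $\cA\to V^{\cA}/\hbar V^{\cA}$. Evaluating $a(\varnothing)$ at $x_0=0$ and $\hbar=0$ gives a left inverse, because \eqref{corr} reduces to $\prod_ie^{x_i\cdot T}f_i$. So the surjection is an isomorphism. An element of negative charge is then divisible by every power of $\hbar$, and hence is zero.

It remains to identify the bracket for arbitrary $a,b\in V^{\cA}$. By associativity \cite[Theorem~5.1]{BN}, $(a(z)b)(\varnothing)$ is obtained from \eqref{corr} by expanding one group of insertions about $x_0+z$ and another about $x_0$. Modulo $\hbar^2$, a singularity in $z$ comes only from the partitions consisting of singletons and one pair that joins the two groups. By (T3), \eqref{leib1} and \eqref{leib2}, these terms add up to $\hbar\br{\bar a}z{\bar b}$ at $x_0=0$.
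\end{proof}

\subsection{Lifts of the Symmetries}

\begin{proposition}\label{symm}
There is a linear map $\xi\mapsto\hat\xi$ from $\s$ to the $\CC[\hbar]$-linear operators on $V^{\cA}$, homogeneous in the charge, which reduces modulo $\hbar$ to the classical action and satisfies
\begin{equation}\label{cov}
[\hat\xi,a(z)]=(\hat\xi_za)(z),\qquad
[T_\mu,\hat\xi]=\widehat{[T_\mu,\xi]},\qquad
[Q_a,\hat\xi]=\widehat{[Q_a,\xi]}.
\end{equation}
Moreover, $\hat T_\mu=T_\mu$ and $\hat Q_a=Q_a$.
\end{proposition}

\begin{proof}
Let $Z=\CC\oplus\s^*$ be the commutative algebra in which $\s^*$ has square zero. Let $T_\mu$ and $Q_a$ act on it by the coadjoint action, and regard it as a commutative vertex algebra. Then $Z\otimes V^{\cA}$ is a quantization of $Z\otimes\cA$, which has no charges below $-1$. For dual bases $\xi^i,\xi_i$ of $\s^*$ and $\s$, the map
\[
\varphi(f)=1\otimes f+\sum_i\xi^i\otimes\xi_if
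\]
is a homogeneous homomorphism that commutes with $T_\mu$ and $Q_a$. It preserves the bracket by \eqref{covbr}. By Lemma~\ref{lift} with $r=2$, it lifts to $V^{\cA}\to Z\otimes V^{\cA}$. By uniqueness, the lift has the form $a\mapsto1\otimes a+\sum_i\xi^i\otimes\hat\xi_ia$. Relations \eqref{cov} express that it is an equivariant homomorphism.

The differences $\hat T_\mu-T_\mu$ and $\hat Q_a-Q_a$ are derivations that commute with $\Lambda_2$ and take values in $\hbar V^{\cA}$. So they vanish in charges $\le2$, and hence everywhere.
\end{proof}

\section{The Gauge Theory Vertex Algebra}\label{results}

This section contains the main results. We glue the charts, verify the superconformal relations, construct conserved currents, and compare the resulting algebra with free fields. The coupling constant $g$ is again a variable.

\subsection{Gluing the Charts}
Let $M$ be a superspace with commuting translations and with a symmetric, translation invariant two-point function taking values in $\CC[z]_{z^2}$. Wick's formula makes $\Sym M$ a vertex algebra \cite[Sect.~5]{N}, which we call a \textbf{Wick algebra}. Let $\cF=\Sym(\g^*\otimes U)[\hbar]$ be the Wick algebra whose two-point function is $\hbar$ times the propagator of \eqref{action} at $g=0$. This is the algebra of $\dim\g$ free $\mathcal N=4$ Maxwell multiplets.

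\begin{theorem}\label{main}
For every complex simple Lie algebra $\g$ there is a $\CC[g,\hbar]$-linear vertex algebra $V$ over $\CC^4$ with the following properties.

\smallskip
{\rm(a)} $V$ is a quantization of the algebra $\cC$ of all gauge invariant local observables of the theory \eqref{action}.

\smallskip
{\rm(b)} $V/gV\cong\cF^G$.

\smallskip
{\rm(c)} The Lie superalgebra $\s=\mathfrak{psl}(4|4)$ acts on $V$, lifting its action on $\cC$. It annihilates the vacuum, and $[\xi,a(z)]=(\xi_za)(z)$.

\smallskip
{\rm(d)} The dilatation is diagonalizable on $V$. Its eigenspaces $V_{[\Delta]}$ are free $\CC[g,\hbar]$-modules of finite rank, equal to the dimension of the corresponding part of $\Sym(\g^*\otimes U)^G$. In particular, $V_{[0]}=\CC[g,\hbar]\vac$, and the other eigenvalues lie in $\{2,\frac52,3,\dots\}$.

\smallskip
{\rm(e)} The vacuum correlation functions belong to $\CC[g,\hbar][x_1,\dots,x_n][1/x_{ij}^2]$ and are $\s$-invariant.

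\smallskip
{\rm(f)} The specializations $V(g,\hbar)$ at complex numbers with $g\hbar\ne0$ are all isomorphic. For each nonzero $a\in V(g,\hbar)$ there is an element $b$ with $\langle0|b(z)a\ne0$.
\end{theorem}

Here $\langle0|$ is the projection onto $V_{[0]}$.

\begin{proof}
(a) By Remark~\ref{coupling}, after rescaling $\hbar$ by $g^2$ the algebra $V^{\cA}[g^{\pm1}]$ is a quantization of a localization of $\cC$. For $h$ as in Lemma~\ref{onepres}, let $V^h$ be its subalgebra generated over $\CC[\hbar]$ by $\Lambda_1\cC[1/h]_{\le3}$, where we use \eqref{low}. By Lemmas~\ref{onepres} and~\ref{span}, the map $\cC[1/h]\to V^h/\hbar V^h$ is surjective. It is injective because its composite with the map to $\cA[g^{\pm1}]$ is. So $V^h$ is a quantization of $\cC[1/h]$.

By Lemma~\ref{onepres} and Nakayama's lemma, $V^h$ is also generated by $\Lambda_2\cC[1/h]_{\le2}$. Hence it is stable under $\Lambda_2$. The operators $\hat\xi$ map $\cC[1/h]_{\le2}$ into $\cC[1/h]_{\le3}$, so by \eqref{cov} they preserve $V^h$. We define
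\[
V=V^{h_1}\cap V^{h_2}\cap V^{h_3}.
\]
This is the cohomology $H^0$ of the \v Cech complex
\begin{equation}\label{cech}
\bigoplus_iV^{h_i}\longrightarrow\bigoplus_{i<j}V^{h_ih_j}\longrightarrow V^{h_1h_2h_3}.
\end{equation}
Modulo $\hbar$, it is the $G$-invariant part of the \v Cech complex of $\cJ$ for the regular sequence $h_1,h_2,h_3$. So the reduction has $H^0=\cC$ and $H^1=0$. By the long exact sequence, $\hbar$ is surjective on $H^1$ of \eqref{cech}. This module is bounded below in charge, so it vanishes. The same sequence now gives $V/\hbar V=\cC$.

\smallskip
(b) Lifting a homogeneous basis of $\cC[1/h]$ shows that $V^h$ is free over $\CC[g,\hbar]$. Hence $V^h/gV^h$ is a quantization of $\cC[1/h]|_{g=0}$. In Wick's formula, the term with $n$ contractions is $\hbar^n$ times a bidifferential operator of charge $-4n$. So the formula extends, as a finite sum, to $\cF[1/h]$, and $\cF[1/h]^G$ is another quantization of the same algebra. Lemma~\ref{lift} with $r=1$ gives isomorphisms between the two, compatible with the inclusions of charts. We obtain a homomorphism
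\[
V/gV\longrightarrow\bigcap_i\cF[1/h_i]^G=\cF^G .
\]
It is bijective modulo $\hbar$, hence bijective.

\smallskip
(c) We must show that $\delta(\xi,\eta)=[\hat\xi,\hat\eta]-\widehat{[\xi,\eta]}$ vanishes on $V^h$. By \eqref{cov}, $\delta$ is equivariant for $T_\mu$ and $Q_a$, it vanishes when one argument is $T_\mu$ or $Q_a$, and
\[
[\delta(\xi,\eta),a(z)]=(\delta(\xi_z,\eta_z)a)(z).
\]
The operator $\delta(\xi,\eta)$ takes values in $\hbar V^h$. For homogeneous $\xi,\eta$, it therefore annihilates $\cC[1/h]_{\le2}$ unless both belong to $\s_1$.

First let $\eta$ be the dilatation or an element of the dotted $\mathfrak{sl}_2$. Then $[\eta,Q_a]$ is a multiple of $Q_a$, and $[\eta,T_\mu]$ is a translation. So the space $\delta(\s,\eta)$ is stable under commutators with $Q_a$ and $T_\mu$. It annihilates $\cC[1/h]_{\le2}$, hence all generators, and so it is zero. Thus $\delta$ is also equivariant for these elements $\eta$.

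Now let $\xi,\eta\in\s_1$ have definite dimensions. Then $\delta(\xi,\eta)$ annihilates the elements of charge $\le1$ and their products. It maps $\cC[1/h]_2$ to $\hbar\,\cC[1/h]_0$, linearly over $\cC[1/h]_0$. So for each scalar component $\phi$ there is $b\in(\cJ_0[1/h]\otimes\g)^G$ such that
\[
\delta(\xi,\eta)(e,\phi)=\hbar\,(e,b)\qquad\text{for all }e\in(\cJ_0[1/h]\otimes\g)^G .
\]
These elements agree on overlaps of charts, so $b$ is a polynomial. Its dimension is at most $2$. The only polynomial covariants of charge $0$ and dimension at most $2$ are linear combinations of the $F_{\dot\alpha\dot\beta}$. They have dimension $2$, which forces both $\xi$ and $\eta$ to be combinations of the $Q_{\alpha i}$. In that case $b$ is invariant under the dotted $\mathfrak{sl}_2$. So $b=0$ in all cases.

Over $\cC[1/h]_0$, the space $\cC[1/h]_2$ is spanned by derivatives of the $(e,\phi)$ and by products of elements of charge $1$. Hence all $\delta(\xi,\eta)$ vanish in charges $\le2$. By equivariance they vanish on the generators, and so on $V^h$. The action annihilates $\vac$ because the lift in Proposition~\ref{symm} preserves the vacuum.

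\smallskip
(d) We take the basis of $U_0$ defining the $h_i$ to be homogeneous. Then $V^h$ is generated by eigenvectors of the dilatation, so the dilatation is diagonalizable on $V^h$ and on $V$. A homogeneous $\CC[g]$-basis of $\cC$ lifts to a homogeneous $\CC[g,\hbar]$-basis of $V$. The assertion follows from Lemma~\ref{jets}, since $\g^*$ has no invariant vectors.

\smallskip
(e) For $N\gg0$, the series $\prod_{i<j}(x_{ij}^2)^Na_1(x_1)\cdots a_n(x_n)\vac$ is a power series \cite[Theorem~4.1]{BN}. If the $a_i$ have definite dimensions, its vacuum component is homogeneous in the $x_i$, so it is a polynomial. Elements of $\s$ change the dimension by at most $1$, so $\langle0|$ is invariant by (c) and (d).

\smallskip
(f) By construction, $V[1/g]$ is obtained from the algebra at $g=1$ by adjoining $g^{\pm1}$ and rescaling $\hbar$. The charge grading allows an arbitrary further rescaling of $\hbar$. This proves the first statement. The Wick pairing is nondegenerate on $\cF|_{\hbar=1}$, and by averaging it is so on the invariants. Fix $\Delta$. By (b), finitely many Laurent coefficients of functions $\langle0|b(z)a$ separate the elements $a$ of dimension $\le\Delta$ at $(g,\hbar)=(0,1)$. By (d) they do so for small $g\ne0$. The second statement now follows from the first.
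\end{proof}

\subsection{Conserved Currents}
A \textbf{conserved current} is a vector $j^\mu(z)$ of linear combinations of fields of $V$, with coefficients polynomial in $z$, such that $\partial_\mu j^\mu=0$. Its \textbf{flux} is the operator that sends $a$ to the flux through the unit sphere of the part of degree $-3$ of $j^\mu(z)a$. The flux depends only on the singular part.

\begin{proposition}
For every $\xi\in\s$, the operator $\hbar\xi$ on $V$ is the flux of a conserved current. The currents of the translations can be chosen with constant coefficients and dimension $4$, so that they form an energy--momentum tensor.
\end{proposition}

\begin{proof}
Let $\xi\in\s_{-1}$. Its classical Noether current $j$ is gauge invariant and has charge $3$. By \eqref{low} it is a conserved current of $V$. Denote its flux by $\hbar\xi'$.

The divergence of $j$ is, up to sign, the variation of the fields paired with the field equations. For a solution with source $\varepsilon f(0)$ this gives the flux $\varepsilon\,\xi f$ around $0$, if the sign of $j$ is suitably chosen. By (T3), $\xi'=\xi$ modulo $\hbar$. Both operators have charge $-1$, so they agree in charges $\le4$, and in particular on the generators of $V^h$.

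Apply Stokes' theorem on $\RR^4\setminus\{0,z'\}$ to the homogeneous components of the series that represents $j(z)a(z')b$ in \cite[Theorem~5.1]{BN}. We obtain $[\xi',a(z')]=(\xi'_{z'}a)(z')$. Hence $\xi'=\xi$.

By Theorem~\ref{main}(c), the commutator of an element of $\s$ with a flux is again the flux of a conserved current. Since $\s$ is simple, the first assertion follows. Translations are anticommutators of the $Q_{\alpha i}$ with the translation invariant elements of $\s_{-1}$, which gives the second.
\end{proof}

\subsection{Comparison with Free Fields}
We will distinguish $V$ from Wick algebras by counting the light cones along which one field can be singular simultaneously. The \textbf{total singular part} of a series in $M\ps{y_1}_{y_1^2}\cdots\ps{y_n}_{y_n^2}$ is its class modulo sums of series that are regular in at least one $y_i$. It is obtained by taking singular parts successively, and it is compatible with multiplication by power series. Put $\Pi=\prod_{i<j}y_{ij}^2$.

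We say that an element $a$ of a vertex algebra has \textbf{finite degree} if there is an integer $d$ such that, for all $n>d$ and all $b_1,\dots,b_n$, the series
\begin{equation}\label{degree}
\Pi^N\,b_1(y_1)\cdots b_n(y_n)\,a
\end{equation}
has zero total singular part for $N\gg0$. In a Wick algebra, a polynomial of degree $d$ can be contracted with at most $d$ of the $b_i$. So every element has finite degree. This property passes to subalgebras and quotients.

\begin{theorem}\label{nonfree}
For $g\hbar\ne0$, the element $a=(F_{\dot\alpha\dot\beta},F^{\dot\alpha\dot\beta})$ of $V(g,\hbar)$ does not have finite degree. Consequently, $V(g,\hbar)$ is not a subquotient of any Wick algebra.
\end{theorem}

\begin{proof}
We may take $g=\hbar=1$. Suppose that $a$ has finite degree, and fix $n>\max(d,1)$. Setting $\hbar=1$ is injective in each charge, so \eqref{degree} has zero total singular part also for variable $\hbar$. Dividing by $\hbar^n$ and reducing modulo $\hbar$, we find
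\begin{equation}\label{iter}
\Pi^N\br{b_1}{y_1}{\cdots\br{b_n}{y_n}a\cdots}=0
\end{equation}
for all $b_i\in\cC$ and $N\gg0$.

We use \eqref{iter} only for the nine observables $b=(F_{\dot\alpha\dot\beta},B_{\alpha\beta})$. Choose a subalgebra $\mathfrak{sl}_2\subset\g$. At a solution with values in $\mathfrak{sl}_2$, the system \eqref{laplace} splits into a part along $\mathfrak{sl}_2$ and a part along its orthogonal complement, and $db$ vanishes on the latter. So restriction to such solutions commutes with taking the bracket with $b$, up to the normalization of the Killing form. We may therefore assume that $\g=\mathfrak{sl}_2$. By (T3) and \eqref{iter}, in every tree system the series
\begin{equation}\label{zero}
\Pi^N\,W(b_1(y_1),\dots,b_n(y_n),a(0))
\end{equation}
then has zero total singular part.

We compare this with the 't~Hooft ansatz $A_\mu=\Sigma_{\mu\nu}\partial_\nu\log\rho$, where $\Sigma$ is the standard constant $\mathfrak{sl}_2$-valued self-dual two-form \cite{JNR}. For this connection, $F_{\alpha\beta}$ is a constant multiple of $\rho^{-1}(\partial^2\rho)\,\Sigma_{\alpha\beta}$. Where $\partial^2\rho=0$, the observable $a$ is a nonzero multiple of $\partial^2\partial^2\log\rho$. Take
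\[
\rho=\rho_0+\sum_{j=1}^n\frac{\varepsilon_j}{(x-y_j)^2},\qquad
\rho_0=1+\frac1{(x-x_*)^2},
\]
with $x_*\ne0$ real and with distinct real $y_j$ near $0$. The usual gauge transformation, which does not depend on the $\varepsilon_j$, removes the singularity at $x_*$, and the connection is smooth at infinity. For $\varepsilon=0$ we obtain the basic instanton. Its three curvature components form a basis of $\mathfrak{sl}_2$ at each point, and we use it as $A^0$ in Sect.~\ref{sources}.

Let $\Phi$ consist of this connection, with all other fields zero, and let $R=\CC[\varepsilon_1,\dots,\varepsilon_n]/(\varepsilon_j^2)$. Then $\Phi$ is the critical point of a functional \eqref{func} with $S'=0$, with constants $c'_\nu=-c_\nu(\Phi)$, and with $\mu_\nu=0$. The source at $y_j$ is a linear combination of the nine observables $b$ with coefficients in $\varepsilon_jR$. These coefficients and the $c'_\nu$ are holomorphic in $y_1,\dots,y_n$ near $0$, apart from poles along $y_{ij}^2=0$.

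By \eqref{envelope}, $a(\Phi)(0)$ is a sum over the subsets $I\subset\{1,\dots,n\}$ of such coefficients times tree functions with insertions at $0$ and at the $y_i$, $i\in I$. Multiply it by a large power of $\Pi$. The terms with $j\notin I$ become regular in $y_j$, and the remaining terms are multiples of \eqref{zero}. So the total singular part vanishes. Taking the coefficient of $\varepsilon_1\cdots\varepsilon_n$, we conclude that
\begin{equation}\label{explicit}
\Pi^N\,\partial^2\partial^2\Bigl(\rho_0^{-n}\prod_{j=1}^n\frac1{(x-y_j)^2}\Bigr)\Big|_{x=0}
\end{equation}
has zero total singular part for $N\gg0$.

Multiply \eqref{explicit} by $(y_1^2\,y_2^2)^2$. A term remains singular in both $y_1$ and $y_2$ only if two of the four derivatives fall on each of the first two factors of the product. Hence the total singular part is that of
\[
256\,\rho_0(0)^{-n}\,\frac{\Pi^N\,(y_1\cdot y_2)^2}{y_1^2\cdots y_n^2}.
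\]
The numerator does not vanish identically on the product of the cones $y_j^2=0$. So the total singular part is nonzero, which is a contradiction.
\end{proof}

\section{Concluding Remarks}\label{conclusions}

We have shown that the axioms of \cite{N,BN}, including the Jacobi identity, are satisfied by the gauge invariant fields of a non-abelian gauge theory with conformal symmetry. The construction is not formal in the coupling constant. Every structure constant is a polynomial in $g$ and $\hbar$, and inside a vacuum correlation function the OPE is an expansion of a rational function.

Supersymmetry enters through the charge in which the observables can be presented. One supercharge gives a presentation in charges at most $3$, which determines the quantization. A second supercharge lowers the bound to $2$. The extra unit of charge is what allows all of $\mathfrak{psl}(4|4)$ to be lifted in Proposition~\ref{symm}, and it takes the place of a computation of the beta function.

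Two questions are not addressed here. One is whether the construction extends to the twistorial theories of \cite{C}, where the anomaly is cancelled without supersymmetry. The other concerns the full $\mathcal N=4$ theory, which is obtained from \eqref{action} by adding an observable of charge $8$ whose leading term is $(B,B)$ \cite{Wi,BMS}. Correlation functions with insertions of this observable are used in the physics literature as loop integrands \cite{CDE}. Theorem~\ref{main} provides such rational functions for arbitrary local observables and any number of insertions. Their integration over the insertion points remains to be studied.

\end{document}
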